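# Two-sided bounds for the stability time of plane waves of the cubic NLS on a torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faou, Gauckler and Lubich proved that, for almost every mass, an $\varepsilon$-perturbation in $H^s$ of a plane wave stays of size $O(\varepsilon)$ up to time $\varepsilon^{-N}$, provided $s$ exceeds an unspecified threshold depending on $N$. We show that in dimension $d\ge2$, for $N>4$, the optimal threshold lies between $N/2-1$ and $d+280N^2$. In particular, the stability time in a fixed Sobolev space is polynomial in $1/\varepsilon$. For Gevrey and analytic perturbations we prove stability, in the same norm, up to time $\exp(cL^{3/2}/\sqrt{\log L})$, where $L=\log(1/\varepsilon)$.

## 1. Introduction

Consider
$$i\partial_tu=-\Delta u+\lambda|u|^2u,\qquad x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d,\quad\lambda=\pm1,\tag{1.1}$$
and the plane wave with initial value $\rho e^{im\cdot x}$, $\rho>0$. Integrals are taken with respect to normalized measure. We assume the linear stability condition $\mu:=\lambda\rho^2>-1/2$, and put
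$$\kappa=\max\{(1+2\mu)^{1/2},(1+2\mu)^{-1/2}\}.$$
For $s,a\ge0$ and $0<\theta\le1$, let
$$w_j=\max(1,|j|)^se^{a|j|^\theta},\qquad \|u\|_w^2=\sum_jw_j^2|u_j|^2,\qquad [u]_w=\|e^{-im\cdot x}u-u_m\|_w .$$
When $a=0$ we write $\|u\|_s$ and $[u]_s$.

### Previous results

Faou, Gauckler and Lubich [FGL] proved that for every $N$ there is $s_0$ such that, for almost every $\rho$, all $s\ge s_0$ and all small $\varepsilon$,
$$\|u(0)\|_{L^2}=\rho,\quad[u(0)]_s\le\varepsilon\quad\Longrightarrow\quad[u(t)]_s\le C\varepsilon\ \text{ for }|t|\le\varepsilon^{-N}.\tag{1.2}$$
There are versions for other nonlinearities [W] and other manifolds [BFM, BFLM, BBGI]. To my knowledge, no explicit $s_0(N)$ has been given, and it was not known whether $s_0$ must depend on $N$. A remark in [FGL] suggests, without proof, times $\exp(L^{1+\beta})$ with $\beta<1$ for analytic data. It refers to [FG], whose small-divisor estimate uses infinitely many parameters.

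Quantitative results are known for other equations.

- With infinitely many parameters, $N$ can be taken proportional to $s$ [BMP].
- With a single parameter, as here, the best Sobolev exponent I know is $N\sim s^{1/3}$, due to Feola and Massetti [FM] for the one-dimensional beam equation.
- Yu and Li [YL] obtain the time $\exp(cL^{3/2}/\sqrt{\log L})$ for one-parameter equations on the circle, with $\theta<1$. They assume growing spectral gaps, which fails for our problem when $d\ge2$.

In the opposite direction, Hani [H] proved instability of plane waves for $0<s<1$; see also [GHHMP]. Chen [Ch] recently showed, for $\lambda=1$, $d=2$ and $s\ge2$, that every $H^s$ neighbourhood of a plane wave contains a datum with unbounded orbit. That statement gives no escape time in terms of the size of the neighbourhood, so it does not restrict (1.2).

### New results

**Theorem A.** *There is a set $\mathcal G\subset(-1/2,\infty)$ of full measure, consisting of transcendental numbers, with the following property. Let $\mu\in\mathcal G$ and $d\ge1$, and consider either of the cases*

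1. $a=0$, $N\ge1$, $s\ge d+280N^2$, *and* $T=\varepsilon^{-N}$;
2. $a>0$, $0<\theta\le1$, $s\ge d$, *and* $T=\exp\Big(\dfrac{\sqrt\theta}{35}\dfrac{L^{3/2}}{\sqrt{\log L}}\Big)$, *where* $L=\log\frac1\varepsilon$.

*There is $\varepsilon_0>0$, independent of $m$, such that if $\varepsilon\le\varepsilon_0$ and*
$$\big|\|u(0)\|_{L^2}-\rho\big|\le\varepsilon,\qquad[u(0)]_w\le\varepsilon,$$
*then the solution exists and satisfies $[u(t)]_w\le2\kappa\varepsilon$ for $|t|\le T$.*

The hypotheses hold on the whole $\varepsilon$-ball around the plane wave, with no exact mass constraint. Case 2 includes analytic data, with no loss in the radius of analyticity.

**Theorem B.** *Let $d\ge2$ and $s>1$, and let $\mu>-1/2$ be transcendental. For every $K\ge1$ there is $C$ such that, for every $0<\varepsilon\le1$, some smooth solution of (1.1) satisfies*
$$\|u(0)\|_{L^2}=\rho,\qquad[u(0)]_s\le\varepsilon,\qquad[u(T)]_s\ge K\varepsilon\quad\text{for some }0<T\le C\varepsilon^{-2s-2}.$$

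Thus (1.2) is false, for any constant, when $s>1$ and $N>2s+2$. Let $s_*(N)$ be the infimum of those $s_0$ such that (1.2) holds for all $s\ge s_0$, with constants allowed to depend on $s$ and $\rho$. The two theorems give the following.

**Corollary.** *For $d\ge2$, $\mu\in\mathcal G$ and $N>4$,*
$$N/2-1\ \le\ s_*(N)\ \le\ d+280N^2 .$$

Transcendental masses are dense. Hence Theorem B with $K=\varepsilon^{-2}$ also shows that, for $d\ge2$, every plane wave with $\mu>-1/2$ is orbitally unstable in $H^s$ for every $s>1$. This includes the range $1<s<2$ and the focusing case.

I do not determine the exact order of $s_*(N)$.

### Method

Theorem A rests on Proposition 3.2. It bounds a divisor of order $p$ from below by a power $O(p)$ of the product of all its indices except the two largest. The bound is uniform in those two indices, although the spectral gaps do not grow. The Vandermonde argument comes from [BG, FGL]. Product-type bounds, and the use of the energy relation for nearly resonant monomials, follow [B, BMP, FM].

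For Theorem B we use the cascade of [CKSTT], dilated by a factor $R$. The plane wave detunes its resonances by order $R^{-2}$, which for $s>1$ is much larger than the nonlinear coupling. We add small low-frequency "pump" modes, one orthogonal to each mode of the cascade, and choose their amplitudes to cancel the detuning exactly. Chen [Ch] also compensates such shifts, by a different mechanism based on one-dimensional finite-gap solutions.

## 2. Coordinates and normal form

By Galilean invariance we take $m=0$. We use the standard local theory in the algebras defined by $\|\cdot\|_w$, $s>d/2$. A smooth solution remains smooth as long as $\sum|u_j|$ stays bounded.

In this section $\mu$ ranges over a compact interval $J\subset(-1/2,\infty)$. Constants may depend on $J$, $d$ and $w$.

### Reduction

Let $\|u\|_{L^2}=\rho$, and write
$$u=\rho e^{i\varphi}\big(\sqrt{1-\mathcal N}+z\big),\qquad\int z=0,\qquad\mathcal N=\int|z|^2 .$$
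By [FGL, §§2.2–2.3], as long as $\mathcal N<1$ we have $i\dot z_j=\partial H/\partial\bar z_j$, where
$$H=\int|\nabla z|^2+\frac\mu2\int\big|\sqrt{1-\mathcal N}+z\big|^4.$$
Up to an additive constant, $H=H_2+\sqrt{1-\mathcal N}\,P_3+P_4$, with
$$\begin{gathered}H_2=\int|\nabla z|^2+2\mu(\operatorname{Re}z)^2,\qquad P_3=2\mu\int|z|^2\operatorname{Re}z,\\ P_4=\frac\mu2\Big(\int|z|^4-\mathcal N^2\Big)-2\mu\,\mathcal N\int(\operatorname{Re}z)^2 .\end{gathered}\tag{2.1}$$
For $n\ge1$ and $j\neq0$, put
$$\Omega_n=\sqrt{n^2+2n\mu},\qquad\omega_j=\Omega_{|j|^2},\qquad\beta_j=|j|/\sqrt{\omega_j}.$$
Let $\beta$ be the Fourier multiplier with symbol $\beta_j$. The substitution $z=\beta\operatorname{Re}\xi+i\beta^{-1}\operatorname{Im}\xi$ is symplectic. It gives $H_2=\sum\omega_j|\xi_j|^2$ and
$$\kappa^{-1/2}\|\xi\|_w\le\|z\|_w\le\kappa^{1/2}\|\xi\|_w.\tag{2.2}$$
We will use the elementary estimates
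$$\Omega_n\ge1/C,\qquad\Omega_{n+1}-\Omega_n\ge1,\qquad\Omega_n=n+\mu-\frac{\mu^2}{2n}+O(n^{-2}).\tag{2.3}$$

### Polynomials

Write $\xi_j^+=\xi_j$ and $\xi_j^-=\bar\xi_j$. As in [FG, BFM], let $\mathcal P_p$ be the space of real-valued polynomials
$$F=\sum_{\sigma_1j_1+\dots+\sigma_pj_p=0}F_{j,\sigma}\,\xi_{j_1}^{\sigma_1}\cdots\xi_{j_p}^{\sigma_p}$$
with symmetric coefficients and $\|F\|=\sup|F_{j,\sigma}|<\infty$. The condition under the sum says that the *momentum* is zero. Expanding the square root gives $H=H_2+\sum_{p\ge3}P_p$, with $P_p\in\mathcal P_p$ and $\|P_p\|\le C_0^{p-2}$.

Let $X_F=-i\partial_{\bar\xi}F$ and $\{F,G\}=dF(X_G)$. In a bracket, the contracted index is determined by the others through the momentum condition. Hence
$$\|\{F,G\}\|\le2pq\|F\|\|G\|\qquad(F\in\mathcal P_p,\ G\in\mathcal P_q).\tag{2.4}$$
Put $|\xi|_W=\sum e^{a|j|^\theta}|\xi_j|$. Subadditivity of $|j|^\theta$ and Young's inequality give
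$$|X_F(\xi)|_W\le C^p\|F\||\xi|_W^{p-1},\qquad\|X_F(\xi)\|_w\le C^p\|F\||\xi|_W^{p-2}\|\xi\|_w,\tag{2.5}$$
together with the corresponding multilinear bounds.

The *divisor* of a monomial is the signed sum
$$D=\sum_{i=1}^p\sigma_i\Omega_{n_i}=\sum_n\nu_n\Omega_n,\qquad n_i=|j_i|^2,\quad\nu_n=\sum_{i:\,n_i=n}\sigma_i .$$
We call the sum, or the monomial, *trivial* if all $\nu_n$ vanish. The operator $\{H_2,\cdot\}$ multiplies a monomial by $iD$. With $J_n=\sum_{|j|^2=n}|\xi_j|^2$, the operator $\{J_n,\cdot\}$ multiplies it by $i\nu_n$.

**Lemma 2.1.** *There are $C_1,c_1>0$ with the following property. Let $r\ge3$, $0<\delta\le1$ and $M=C_1^r/\delta$. There is a symplectic map $\Phi$ such that $\Phi^{\pm1}$ are defined for $|\xi|_W<c_1/M$, preserve smoothness, and satisfy*
$$\|\Phi^{\pm1}(\xi)-\xi\|\le M|\xi|_W\|\xi\|\tag{2.6}$$
*in both norms $|\cdot|_W$ and $\|\cdot\|_w$. Moreover,*
$$H\circ\Phi=H_2+\sum_{p\ge3}Z_p,\qquad Z_p\in\mathcal P_p,\qquad\|Z_p\|\le\delta M^{p-2},$$
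*and for $p\le r$ every monomial of $Z_p$ has $|D|<\delta$.*

*Proof.* We normalize the degrees $q=3,\dots,r$ in turn. Suppose the current homogeneous terms, still denoted $P_p$, satisfy $\|P_p\|\le\delta B^{p-2}$ for all $p\ge3$. Initially this holds with $B=C_0/\delta$.

Let $F$ be the part of $P_q$ with $|D|\ge\delta$. Define $\chi_q$ by multiplying each coefficient of $F$ by $i/D$. Then $\{H_2,\chi_q\}=-F$ and $\|\chi_q\|\le B^{q-2}$.

By (2.5), the complexified flow of $\chi_q$ exists for complex times $|t|\le2$ on a ball $|\xi|_W\le c/B$. Its relative displacement in either norm is at most $(CB|\xi|_W)^{q-2}$. It preserves smoothness by the second bound in (2.5) and Gronwall's inequality. Taylor expansion in $t$ shows that the time-one map transforms the Hamiltonian into
$$H_2+\sum_{\ell\ge0}\sum_{p\ge3}\frac{\mathrm{ad}^\ell P_p}{\ell!}-\sum_{\ell\ge0}\frac{\mathrm{ad}^\ell F}{(\ell+1)!},\qquad\mathrm{ad}=\{\cdot,\chi_q\}.$$
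This removes $F$ and leaves lower degrees unchanged.

At most $p'$ of these terms have degree $p'$. By (2.4), each has norm at most
$$\delta B^{p'-2}\frac{(2qp')^\ell}{\ell!}\le\delta B^{p'-2}(6e)^{p'},$$
since $2q\le6^{q-2}$ and $\ell(q-2)\le p'$. So the inductive bound holds again with $B$ replaced by $(12e)^3B$. Composing the flows and summing the geometric series of displacements proves the lemma. ∎

If every cubic monomial has $|D|\ge\delta$, the proof gives
$$Z_3=0,\qquad Z_4=\text{the part of }P_4+\tfrac12\{P_3,\chi_3\}\text{ with }|D|<\delta.\tag{2.7}$$
All solutions used below are continuous in $H^{d+3}$, hence $C^1$ in $H^{d+1}$. The chain rule therefore applies, and $\zeta=\Phi^{-1}(\xi)$ solves Hamilton's equations for $H\circ\Phi$.

## 3. Small divisors

In this section constants depend only on $J$, and derivatives are taken in $\mu$.

We use the classical sublevel estimate: if $q\ge1$ and $|\phi^{(q)}|\ge B$ on an interval, then on that interval
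$$\operatorname{meas}\{|\phi|\le\tau\}\le2q(\tau/B)^{1/q}.\tag{3.1}$$
To see this, take a compact subset $E$ of the sublevel set and choose $y_0,\dots,y_q\in E$ with $|y_i-y_k|\ge|i-k||E|/q$. The $q$-th divided difference gives $B/q!\le\tau(2q/|E|)^q/q!$.

**Lemma 3.1.** *Let $f=\sum\nu_n\Omega_n$ be a nontrivial signed sum of at most $p$ frequencies, and let $n_0=\min\{n:\nu_n\ne0\}$. Each derivative $f^{(q)}$, $q\ge0$, takes each value at most $p$ times on $J$. For $0\le q\le p$ and $c\in\mathbb R$,*
$$\operatorname{meas}\{\mu\in J:|f^{(q)}-c|\le\tau\}\le Cp^3n_0^3\,\tau^{1/p}.$$

*Proof.* With $x_n=(n+2\mu)^{-1}$ we have
$$\Omega_n^{(q)}=c_q\Omega_nx_n^q,\qquad c_q=\prod_{i=0}^{q-1}(1-2i),\qquad1\le|c_q|\le(2q)^q\quad(q\ge1).\tag{3.2}$$
The Wronskian of any family of the functions $\Omega_n^{(q+1)}$ with distinct $n$ is a nonzero multiple of a Vandermonde determinant in the $x_n$. So it never vanishes. A nonzero combination of $\ell$ functions whose initial Wronskians never vanish has at most $\ell-1$ zeros [KS, Ch. XI]. Thus $f^{(q+1)}$ has at most $p-1$ zeros, and Rolle's theorem gives the first claim.

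For the second claim, write
$$x^{q+1}\prod_{n>n_0,\ \nu_n\ne0}(x-x_n)=\sum_{i=1}^pb_ix^{q+i},\qquad\sum|b_i|\le C^p.$$
By (3.2),
$$\sum_{i=1}^p\frac{b_i}{c_{q+i}}f^{(q+i)}=\nu_{n_0}\Omega_{n_0}x_{n_0}^{q+1}\prod_{n>n_0,\ \nu_n\ne0}(x_{n_0}-x_n).$$
Here $\Omega_{n_0}x_{n_0}\ge1/C$, $x_{n_0}\ge1/(Cn_0)$ and $x_{n_0}-x_n\ge1/(Cn_0^2)$. Hence, at every point of $J$,
$$\max_{1\le i\le p}|f^{(q+i)}|>B:=(Cn_0^3)^{-p}.$$
Cut $J$ at the points where some $|f^{(q+i)}|$ equals $B$. There are at most $2p^2$ of them. On each remaining interval, one fixed derivative has modulus greater than $B$. If $\tau\le B$, (3.1) gives the bound $(2p^2+1)\,2p\,(\tau/B)^{1/p}$, as required. If $\tau>B$, the claim is trivial. ∎

**Proposition 3.2.** *For almost every $\mu>-1/2$ there is $A\ge1$ such that every nontrivial sum $D=\sum_{i=1}^p\sigma_i\Omega_{n_i}$ with $p\ge3$ and $n_1\ge\dots\ge n_p$ satisfies*
$$|D|\ge(A^pn_3n_4\cdots n_p)^{-35p}.$$

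*Proof.* Fix $J$ and a large $A$. Fix also $p$ and the tail $(\sigma_i,n_i)_{i\ge3}$, and put
$$g=\sum_{i\ge3}\sigma_i\Omega_{n_i},\qquad h=A^pn_3\cdots n_p,\qquad\tau=h^{-5p}.$$
We take $A$ so large that $Cp^4n_3\le h$ for each constant $C$ below.

We claim that the set of $\mu\in J$ for which $|D|<\tau^7$ for some nontrivial sum with this tail has measure at most $3h^{-2}$. The sum of these bounds over all tails is at most
$$3\sum_{p\ge3}A^{-2p}(\pi^2/3)^{p-2},$$
which tends to $0$ as $A\to\infty$. So the claim implies the proposition.

If $|D|<1$, then $n_1-n_2\le|g|+1\le Cpn_3$ by (2.3). For each $n_2$, there are therefore at most $h$ relevant choices of $(n_1,\sigma_1,\sigma_2)$.

*Case 1: $n_2\le h^{15}$.* If $\nu_n=0$ for all $n\le n_3$, then $D$ is a nontrivial sum of at most two frequencies, so $|D|\ge1/C$. Otherwise $n_0\le n_3$, and Lemma 3.1 bounds the measure of $\{|D|<\tau^7\}$ by $Cp^3n_3^3h^{-35}\le h^{-32}$. There are at most $h^{16}$ sums to consider, so this case contributes at most $h^{-2}$.

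*Case 2: $n_2>h^{15}$.* By (2.3), $|D|<1$ forces $\sigma_1=-\sigma_2$ and forces $g$ to be nontrivial. Discard those $\mu$ for which
$$\operatorname{dist}(g,\mathbb Z)\le\tau\qquad\text{or}\qquad|g^{(q)}|\le\tau\ \text{ for some }1\le q\le p.$$
Since $|g'|\le Cp$, only $Cp$ integers are relevant. By Lemma 3.1, the discarded set has measure at most $Cp^4n_3^3h^{-5}\le h^{-2}$. It does not depend on $n_1$ or $n_2$.

Write $D=g+\sigma_1(n_1-n_2)+\psi$. By (2.3), $|\psi|\le C/n_2$. If $n_2>\tau^{-3/2}$, it follows that $|D|\ge\tau/2$ outside the discarded set.

Suppose now that $h^{15}<n_2\le\tau^{-3/2}$. Let $q$ be the least integer with $n_2^q\ge\tau^{-3}=h^{15p}$. Then
$$2\le q\le p,\qquad n_2^q\le\tau^{-9/2}.$$
By (3.2) and $q\le2(q-1)$,
$$|\psi^{(q)}|\le\tfrac12(Cp)^qn_2^{1-q}\le\tfrac12(h/n_2)^{q-1}\le\tfrac12n_2^{-q/3}\le\tau/2 .$$
The set $\{|g^{(q)}|>\tau\}$ consists of at most $2p+1$ intervals, and $|D^{(q)}|\ge\tau/2$ on them. By (3.1), its subset where $|D|<\tau^7$ has measure at most
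$$Cp^2\tau^{6/q}\le Cp^2n_2^{-4/3}.$$
Summing over $n_2>h^{15}$ and over $(n_1,\sigma_1,\sigma_2)$ gives at most $Cp^2h^{-4}\le h^{-2}$. This proves the claim. ∎

We define $\mathcal G$ as the set of transcendental $\mu$ for which Proposition 3.2 holds.

## 4. Proof of Theorem A

Let $\mu\in\mathcal G$, with constant $A$. Put $\rho'=\|u(0)\|_{L^2}$ and $\mu'=\lambda\rho'^2=\mu+O(\varepsilon)$. We apply Section 2 with the parameter $\mu'$, with $\delta=\varepsilon^{1/2}$, and with
$$r=\lfloor2N\rfloor+1\ \text{ in case 1},\qquad r=\Big\lfloor\tfrac1{17}\sqrt{\theta L/\log L}\Big\rfloor\ \text{ in case 2}.$$
In both cases $r^2=o(L)$, so $M\varepsilon=C_1^r\varepsilon^{1/2}\to0$. Define $Y$ by $(A^rY)^{-35r}=2\delta$. Then
$$\log Y=\frac L{70r}-O(r)=(1+o(1))\frac L{70r}.\tag{4.1}$$

Consider a monomial of $Z_p$ with $p\le r$. Its divisor satisfies $|D(\mu')|<\delta$, and hence $|D(\mu)|<\delta+Cr\varepsilon<2\delta$. By Proposition 3.2, the monomial is trivial or has $n_3\cdots n_p>Y$. Let $Z_p'$ be the sum of the nontrivial terms of $Z_p$.

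**Lemma 4.1.** *For $3\le p\le r$,*
$$\|X_{Z_p'}(\zeta)\|_w\le C^p\,\Gamma\,\|Z_p\|\,\|\zeta\|_w^{p-1},\qquad\Gamma=Y^{-(s-d)/2}\exp\big(-\tfrac a2Y^{\theta/(2r)}\big).$$

*Proof.* Consider a term in the $j$-th component of the vector field. Order its $p-1$ indices so that $|k_1|\ge\dots\ge|k_{p-1}|$. They arise by deleting one index from the monomial, so $|k_i|^2\ge n_{i+1}$. Therefore
$$\prod_{i\ge2}|k_i|^2>Y,\qquad|k_2|^2\ge Y^{1/r}.$$
Zero momentum gives $|j|\le p|k_1|$. The bound $|D|<1$ and (2.3) give $|j|^2\le\sum_i|k_i|^2+Cp$. By concavity of $x^{\theta/2}$,
$$|j|^\theta\le|k_1|^\theta+\frac\theta2|k_1|^{\theta-2}\Big(\sum_{i\ge2}|k_i|^2+Cp\Big)\le|k_1|^\theta+\frac12\sum_{i\ge2}|k_i|^\theta+Cp.$$
It follows that
$$w_j\le C^pw_{k_1}\prod_{i\ge2}e^{a|k_i|^\theta/2}\le C^p\,\Gamma\,w_{k_1}\prod_{i\ge2}\frac{w_{k_i}}{|k_i|^d}.$$
Now apply Young's inequality, using $\sum_kw_k|k|^{-d}|\zeta_k|\le C\|\zeta\|_w$. ∎

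Let $\zeta=\Phi^{-1}(\xi)$, so that $\|\zeta(0)\|_w\le C\varepsilon$. Both $H_2$ and the trivial monomials commute with every $J_n$. They therefore do not contribute to the derivative of $\|\zeta\|_w^2$. As long as $\|\zeta(t)\|_w\le2\|\zeta(0)\|_w$, Lemmas 2.1 and 4.1 and (2.5) give
$$\Big|\frac d{dt}\|\zeta\|_w^2\Big|\le2\delta\Big(\Gamma\sum_{p=3}^r(CM\varepsilon)^{p-2}+\sum_{p>r}(CM\varepsilon)^{p-2}\Big)\|\zeta\|_w^2\le E\,\|\zeta\|_w^2,$$
where $E=C^{r^2}(\varepsilon\Gamma+\varepsilon^{r/2})$. We check that $ET\to0$ as $\varepsilon\to0$.

*Case 1.* Here $r$ is fixed and $r/2>N$. By (4.1), $\Gamma\le C\varepsilon^{(s-d)/(140r)}$, and
$$\frac{s-d}{140r}\ge\frac{2N^2}{2N+1}>N-1.$$
Hence $E=o(\varepsilon^N)$.

*Case 2.* By (4.1),
$$\frac{\theta\log Y}{2r}=(1+o(1))\frac{289}{140}\log L\ge2\log L.$$
So $\Gamma\le e^{-aL^2/2}$ and $E\le e^{-(1/2-o(1))rL}$. Since $rL/2\sim\frac{\sqrt\theta}{34}L^{3/2}/\sqrt{\log L}$, again $ET\to0$.

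By Gronwall's inequality and continuity, the solution exists for $|t|\le T$ and satisfies $\|\zeta(t)\|_w\le(1+o(1))\|\zeta(0)\|_w$. Finally, $[u]_w=\rho'\|z\|_w$, so (2.2) and (2.6) give $[u(t)]_w\le(1+o(1))\kappa\varepsilon\le2\kappa\varepsilon$. ∎

## 5. Proof of Theorem B

It suffices to treat $d=2$, since solutions may be taken independent of the other variables. We have $a=0$, so $|\cdot|_W$ is the $\ell^1$ norm. Constants may depend on $\mu$, $s$ and $K$, but not on $\varepsilon$ or on the large integer $R$ introduced below.

### 5.1 The resonant orbit

Call $(j_1,j_2,j_3,j_4)$ *resonant* if
$$j_1-j_2+j_3=j_4,\qquad|j_1|^2-|j_2|^2+|j_3|^2=|j_4|^2.$$
Call a finite set $\Lambda\subset\mathbb Z^2$ *closed* if $j_4\in\Lambda$ for every resonant quadruple with $j_1,j_2,j_3\in\Lambda$. On $\mathbb C^\Lambda$ consider the Hamiltonian
$$Q(b)=\frac\mu2\sum_{\text{resonant}}b_{j_1}\bar b_{j_2}b_{j_3}\bar b_{j_4}-\frac{3\mu}2\Big(\sum|b_j|^2\Big)^2 .$$
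Its flow is that of the resonant system of [CKSTT], up to a common phase, a rescaling of time and possibly complex conjugation. We use the following consequence of [CKSTT, Proposition 2.1 and Theorem 2.2].

> For $s>1$ and any $K'$, there are a finite closed set $\Lambda$, a solution of $i\dot b=\partial_{\bar b}Q$, and a time $\tau_0>0$ such that
> $$\sum|j|^{2s}|b_j(0)|^2=1,\qquad\sum|j|^{2s}|b_j(\tau_0)|^2>K'^2.\tag{5.1}$$

We take $K'=12\kappa K$.

The resonance relation is invariant under translations and dilations. Translate $\Lambda$ by a small rational vector avoiding finitely many lines and circles, clear denominators, and rescale the solution. This preserves (5.1) and lets us assume that
$$\det(j,j')\ne0,\qquad j\cdot j'\ne0,\qquad j\cdot(j-j')\ne0\qquad\text{for distinct }j,j'\in\Lambda.\tag{5.2}$$
In particular $0\notin\Lambda$.

### 5.2 Pump modes and normal form

For $j\in\Lambda$ put
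$$l_j=2^{e_j}j^\perp,\qquad S_j=\{l\in\mathbb Z^2:|l|=|l_j|\},$$
where $j^\perp$ is $j$ rotated by a right angle and the $e_j$ are positive integers. If $4$ divides $x^2+y^2$, then $x$ and $y$ are even. Hence $S_j\subset2^{e_j}\mathbb Z^2$.

Order $\Lambda$, and choose the exponents so that $2^{e_{j'}}>2|l_j|$ whenever $j'$ comes after $j$. Then the circles $S_j$ are disjoint and have no common chord:
$$(S_j-S_j)\cap(S_{j'}-S_{j'})=\{0\}\qquad(j\ne j').\tag{5.3}$$
Fix an integer $r\ge6(s+1)$, and let $n_*=\max|l_j|^2$.

**Lemma 5.1.** *There is $\delta\in(0,1]$ such that every signed sum $D=\sum\nu_n\Omega_n$ of at most $r$ frequencies with $|D|<\delta$ satisfies*
$$\nu_n=0\ \ (n\le n_*),\qquad\sum\nu_n=0,\qquad\sum n\nu_n=0.\tag{5.4}$$

*Proof.* We first show that $1,\mu,\Omega_1,\Omega_2,\dots$ are linearly independent over $\mathbb Q$. Suppose $c+c'\mu+\sum\nu_n\Omega_n=0$ with integer coefficients and $\nu\ne0$. The product of $c+c'\mu+\sum\pm\nu_n\Omega_n$ over all choices of signs is an integer polynomial in the parameter $\mu$. It is nonzero, because the second derivative of each factor has finitely many zeros on $J$ by Lemma 3.1. This contradicts transcendence. If $\nu=0$, then clearly $c=c'=0$.

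Now suppose there is a sequence of sums violating (5.4) with $D\to0$. After passing to a subsequence, the length and signs are fixed, and each index is either constant or tends to infinity. Let $f$ be the sum of the terms with constant index, and let $\sum'$ run over the others. By (2.3),
$$D=f+\mu\sum\nolimits'\sigma_i+\sum\nolimits'\sigma_in_i+o(1).$$
The integer $\sum'\sigma_in_i$ is therefore eventually constant. By linear independence, $f$ is trivial and eventually $\sum'\sigma_i=\sum'\sigma_in_i=0$. So (5.4) eventually holds, a contradiction. ∎

Apply Lemma 2.1 with these $r$ and $\delta$, and put $Z=\sum_{p\le r}Z_p$. Every monomial of $Z$ satisfies (5.4). No cubic monomial satisfies (5.4), so (2.7) holds.

Let $R$ be a large integer. Call the $l_j$ *pump modes* and the $Rj$, $j\in\Lambda$, *signal modes*. Write $I_j=|\zeta_{l_j}|^2$. The *order* of a monomial is the number of its non-pump factors.

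**Lemma 5.2.** *For large $R$, the polynomial $Z$ has the following structure.*

*(a) Its terms of order at most 2 add up to*
$$V(I)+\sum_{k\text{ non-pump}}V_k(I)|\zeta_k|^2.$$
*Here $V$ and $V_k$ are real polynomials, $V_k(0)=0$, and the degrees and coefficients of $V_k$ are bounded uniformly in $k$.*

*(b) A term of order 3 contains a pump factor and no signal factor.*

*(c) A term of order 4 has an even number of pump factors. If three of its non-pump factors are signal factors, so is the fourth.*

*Proof.* By (5.4), a monomial has equally many $+$ and $-$ factors on each circle $S_j$. The same holds for its factors off the circles, which also satisfy $\sum\sigma_i|k_i|^2=0$. In particular its degree is even.

On each circle, pair the $+$ factors with the $-$ factors, forming as many products $I_j$ as possible. Call a pair *mixed* if it has exactly one pump factor. The momentum of a mixed pair is a nonzero chord of its circle. The pump factors of mixed pairs on the same circle have the same sign. The number of mixed pairs has the parity of the order.

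(a) A single mixed pair would make the total momentum nonzero. Two mixed pairs would have opposite momenta, so they would lie on one circle by (5.3). Their non-pump indices $l,l'\in S_j\setminus\{l_j\}$ would then satisfy $l+l'=2l_j$, which is impossible on a circle. So there is no mixed pair. The non-pump part is thus $1$ or $\zeta_k\bar\zeta_{k'}$, and zero momentum gives $k=k'$. The bounds follow from Lemma 2.1.

(b) The degree is even, so there is a pump factor. Suppose there is a signal factor, with index $Rj$. Then exactly two factors lie off the circles, and there is one mixed pair, with chord $v\ne0$. It follows that $|Rj\pm v|^2=|Rj|^2$, so $R$ divides $|v|^2$. This is impossible for $R>4n_*$.

(c) The first claim follows from the parity of the degree. If there are three signal factors, the fourth non-pump factor also lies off the circles. The four then form a resonant quadruple, and $R\Lambda$ is closed. ∎

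### 5.3 The quartic coefficients

Let $Q_R(b)$ be the value of $Z_4$ when $\zeta_{Rj}=b_j$ for $j\in\Lambda$ and all other coordinates vanish.

**Lemma 5.3.** *As $R\to\infty$, $Q_R\to Q$ coefficientwise. For $j,j'\in\Lambda$, the coefficient of $|\zeta_{Rj}|^2I_{j'}$ in $Z_4$ tends to*
$$\mu\beta_{l_{j'}}^2\,(4\cdot\mathbf 1_{j=j'}-1).$$

*Proof.* We use (2.7), and note that $\beta_k\to1$ as $|k|\to\infty$. Each coefficient of $\{P_3,\chi_3\}$ is a sum of boundedly many terms of size $O(1/|D|)$. Here $D$ is the divisor of a cubic monomial formed from two of the four factors and a third factor whose index is determined by momentum.

*Four signal factors.* Two factors with indices $Rj,Rj'$ give $D=\pm R^2c+O(1)$. For equal signs, $c=|j|^2+|j'|^2\pm|j+j'|^2$. For opposite signs, $c=|j|^2-|j'|^2\pm|j-j'|^2$, and $j\ne j'$ because there is no zero mode. In both cases $c\ne0$ by (5.2), so the bracket contributes $o(1)$.

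For large $R$, the signal monomials with $|D|<\delta$ are exactly the resonant ones. By (2.1), the corresponding part of $P_4$ tends to $Q$.

*Two signal and two pump factors.* Put $k=Rj$, $l=l_{j'}$ and $n=|l|^2$. The coefficient of $|\zeta_l|^2$ is $\gamma=(\beta_l^2+\beta_l^{-2})/2$ in $\mathcal N$, and $\beta_l^2/2$ in $\int(\operatorname{Re}z)^2$. So the contribution of $P_4$ tends to
$$\tfrac\mu2(4\gamma-2\gamma)-\mu(\beta_l^2+\gamma)=-\mu\beta_l^2.$$

In the bracket, each relevant cubic monomial has indices $k$, $l$ and $\pm k\pm l$, and is contracted with its own conjugate. Its divisor tends to infinity unless its two high-frequency factors have opposite signs and $k\cdot l=0$. By (5.2), $k\cdot l=0$ holds exactly when $j=j'$.

In that case the remaining monomials are
$$\zeta_l\zeta_k\bar\zeta_{k+l},\qquad\zeta_l\zeta_{k-l}\bar\zeta_k$$
and their conjugates. The two displayed monomials have divisors tending to $\Omega_n-n$ and $\Omega_n+n$. Their coefficients are real. Splitting $z$ into low and high frequencies, they arise in the limit from the term $4\mu\int|z_{\rm high}|^2\operatorname{Re}z_{\rm low}$ of $P_3$, so both coefficients tend to $2\mu\beta_l$.

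For three distinct modes and $F=g(\zeta_1\zeta_2\bar\zeta_3+\text{c.c.})$, with $g$ real and $D=\omega_1+\omega_2-\omega_3$, the generator is $\chi=\frac{ig}D(\zeta_1\zeta_2\bar\zeta_3-\text{c.c.})$. Direct calculation gives
$$\tfrac12\{F,\chi\}=\frac{g^2}D\big(|\zeta_1\zeta_2|^2-|\zeta_1\zeta_3|^2-|\zeta_2\zeta_3|^2\big).$$
Since $\Omega_n^2-n^2=2n\mu$, the contribution of the bracket for $j=j'$ tends to
$$4\mu^2\beta_l^2\Big(\frac1{\Omega_n-n}-\frac1{\Omega_n+n}\Big)=4\mu\beta_l^2 .\qquad∎$$

### 5.4 Exact tuning

**Lemma 5.4.** *For large $R$ there are $I_j^0\in[C^{-1}R^{-2},CR^{-2}]$ and $\gamma_R\in\mathbb R$ such that*
$$\omega_{Rj}+V_{Rj}(I^0)=R^2|j|^2+\gamma_R\qquad\text{for all }j\in\Lambda.\tag{5.5}$$

*Proof.* For $y\in\mathbb R^\Lambda$ define
$$F_j^R(y)=\frac{R^2}\mu\Big(\omega_{Rj}+V_{Rj}(R^{-2}y)-R^2|j|^2-\mu\Big)+\sum_{j'}\beta_{l_{j'}}^2y_{j'}.$$
By (2.3) and Lemmas 5.2(a) and 5.3,
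$$F_j^R(y)\to4\beta_{l_j}^2y_j-\frac\mu{2|j|^2}$$
locally uniformly. The limit equals $1$ for all $j$ at a point $y^*$. Its coordinates are positive because $\mu>-1/2$.

Fix a closed ball around $y^*$ inside the positive orthant. On this ball, the continuous map
$$y\mapsto\Big(y_j-\frac{F_j^R(y)-1}{4\beta_{l_j}^2}\Big)_{j\in\Lambda}$$
converges uniformly to the constant $y^*$. For large $R$ it has a fixed point $y$, by Brouwer's theorem. Then $F_j^R(y)=1$ for all $j$, which is (5.5) with $I^0=R^{-2}y$. ∎

### 5.5 Following the orbit

Given $0<\varepsilon\le1$, set
$$R=\lceil R_0/\varepsilon\rceil,\qquad c_0=(3\rho\sqrt\kappa)^{-1},\qquad\alpha=c_0\varepsilon R^{-s},\qquad T=\tau_0\alpha^{-2},$$
where $R_0$ is a large constant. Then $c_0R^{-s-1}\le\alpha\le c_0R^{-s}$, so $R^{-r}\le C\alpha^6$. Until $R_0$ is fixed at the end, constants do not depend on it, and $o(1)$ refers to $R\to\infty$, uniformly in $\varepsilon$.

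Take the initial value
$$\zeta_{l_j}(0)=\sqrt{I_j^0},\qquad\zeta_{Rj}(0)=\alpha b_j(0),$$
with all other coordinates zero. Through $\Phi$ and Section 2, this defines a smooth $u(0)$ with $L^2$ norm $\rho$.

Split $\zeta=\zeta^{P}+\zeta^{S}+\zeta^\perp$ into pump, signal and remaining modes. Define $b^R$ by
$$\zeta_{Rj}(t)=\alpha\,e^{-i(R^2|j|^2+\gamma_R)t}\,b_j^R(\alpha^2t).$$
Consider the largest subinterval of $[0,T]$, starting at $0$, on which the solution exists and
$$|\zeta^P(t)|_W\le2|\zeta^P(0)|_W,\qquad|\zeta^\perp(t)|_W\le R^{1/2}\alpha^2,\qquad|b^R(\alpha^2t)-b(\alpha^2t)|\le1.\tag{5.6}$$
On this interval $|\zeta|_W\le C/R$ and $|\zeta^S+\zeta^\perp|_W\le C\alpha$. By (2.5), the vector field of $\sum_{p>r}Z_p$ has $\ell^1$ norm $O(R^{-r})=O(\alpha^6)$. We now improve each bound in (5.6).

*Remaining modes.* By Lemma 5.2(a), $H_2$ and the terms of order at most 2 only rotate the phases of $\zeta^\perp$. By (c), a term of order 4 with a factor in $\zeta^\perp$ has at least two such factors. Using also (b) and the multilinear form of (2.5), we get
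$$|\zeta^\perp(t)|_W\le C\int_0^t\big(R^{-1}|\zeta^\perp|_W^2+\alpha^2|\zeta^\perp|_W+\alpha^4\big)\,dt'.$$
The three terms come from order 3, from order 4, and from higher orders together with the remainder. The first is at most $\alpha^4$ by (5.6). Since $\alpha^2t\le\tau_0$, Gronwall's inequality gives
$$|\zeta^\perp(t)|_W\le C\alpha^2.\tag{5.7}$$

*Pump modes.* By (5.4), $H_2+Z$ commutes with $J_{|l_j|^2}$. This quantity therefore changes by $O(\alpha^6T)=O(\alpha^4)$. It differs from $I_j$ by at most $|\zeta^\perp|_W^2$. Hence
$$I_j(t)=I_j^0+O(\alpha^4)=(1+o(1))I_j^0.\tag{5.8}$$

*Signal modes.* In the equation for $\zeta_{Rj}$, the contributions are as follows.

- By (5.5) and (5.8), $H_2$ and the terms of order 2 give $(R^2|j|^2+\gamma_R+O(\alpha^4))\zeta_{Rj}$.
- Terms of order 3 give nothing.
- Terms of order 4 containing pump factors give $O(R^{-2}\alpha^3)$.
- Terms of order 4 containing factors in $\zeta^\perp$, terms of higher order, and the remainder give $O(\alpha^4)$.

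What is left is $Q_R$. It contains only resonant quadruples, so the phases in the definition of $b^R$ cancel. With $\tau=\alpha^2t$ we obtain
$$i\frac{db^R}{d\tau}=\partial_{\bar b}Q_R(b^R)+O(\alpha+R^{-2}),\qquad b^R(0)=b(0).$$
By Lemma 5.3 and Gronwall's inequality, $b^R-b=o(1)$ uniformly on the interval.

For large $R_0$, all three bounds in (5.6) are thus strictly improved. The Fourier coefficients of $u$ remain bounded in $\ell^1$, so the solution remains smooth. Hence the interval is all of $[0,T]$.

### 5.6 Conclusion

Fix $R_0$ sufficiently large. Since $\alpha R^s=c_0\varepsilon$ and $1/R\le\varepsilon/R_0$, (5.1) gives
$$\|\zeta(0)\|_s\le C/R+c_0\varepsilon\le2c_0\varepsilon,\qquad\|\zeta(T)\|_s\ge\tfrac12K'c_0\varepsilon .$$
As $|\zeta|_W\le C/R$, (2.6) gives $\frac12\|\zeta\|_s\le\|\xi\|_s\le\frac32\|\zeta\|_s$. By (2.2),
$$[u(0)]_s\le3\rho\sqrt\kappa\,c_0\varepsilon=\varepsilon,\qquad[u(T)]_s\ge\frac{\rho K'c_0}{4\sqrt\kappa}\,\varepsilon=K\varepsilon .$$
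Finally, $T=\tau_0c_0^{-2}\varepsilon^{-2}R^{2s}\le C\varepsilon^{-2s-2}$. ∎
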